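# Deformed Erdős–Rényi digraph: sparse directed noise delocalizes the bulk eigenvectors of any matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** We add the normalized adjacency matrix of a directed Erdős–Rényi graph, with $N$ vertices and expected degree $d$, to a deterministic matrix $B$. For $d\ge C\log N$, we prove that all normalized bulk eigenvectors satisfy $\|u\|_\infty^2\le (d+\|B\|)^C/N$, with no assumption on $B$. The order $\log N$ is optimal. If $B$ is sparse, then $d$ may be a large *constant*, and the only obstruction to delocalization is a resonance with a subgraph on $O(\log N/d)$ vertices. For Hermitian $B$, such as an Anderson Hamiltonian in any dimension, there are no resonances away from the real axis. In that case all but a small fraction of the eigenvectors satisfy $\|u\|_\infty^2\le(\log N)^C/N$ at bounded degree.

## 1 Introduction

How far the eigenvectors of a random graph spread over its $N$ vertices depends on the expected degree $d$. A unit vector $u$ is *completely delocalized* if $\|u\|_\infty^2\le N^{-1+o(1)}$. For the undirected Erdős–Rényi graph, this holds for all eigenvectors when $d\ge C\log N$ [HKM]. When $d$ is a small multiple of $\log N$, vertices of large degree destroy it for the extreme eigenvalues [ADK].

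Directed graphs behave differently. Delocalization for dense matrices with independent entries was proved in [RV, AEK], and for the Erdős–Rényi digraph with $d\ge N^c$ in [He]. Alt and Timhadjelt [AT] proved it for $d\ge(1+c)\log N$. Away from the origin they reached $d\ge C(\log N)^{12/13}$ in the bulk and $d\ge C(\log N)^{24/25}$ at the edge. Henheik and Knowles [HK] obtained the optimal isotropic bound in the bulk for $d\ge C(\log N)^2$. At fixed $d$, the eigenvalue distribution converges [SSS], and eigenvector statistics have been studied by the non-rigorous cavity method [MN].

The contrast found in [AT] raises a broader question. Is the absence of localization a feature of one ensemble, or do a few random directed edges destroy localization in whatever system they are added to? A principle of this kind goes back to Hatano and Nelson [HN], who found that non-Hermitian hopping moves eigenvalues of the Anderson model off the real axis and makes their eigenvectors extended. For dense noise added to a deterministic matrix, local laws are available [CCEJ], while polynomially small noise can leave eigenvectors localized [BVZ]. The authors of [HK] point out that their method, which works above $(\log N)^2$, is flexible enough to allow general expectations. We know of no delocalization result with a general deformation at logarithmic or smaller degree.

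We answer the question in the bulk. At degree $C\log N$, directed noise delocalizes the bulk eigenvectors of every matrix $B$ of subpolynomial norm. For sparse $B$ a constant degree suffices, up to an explicit local obstruction. The matrix $B$ need not be normal, translation invariant, locally tree-like or convergent in any sense.

As in [AEK, AT], we bound the diagonal of the resolvent of Girko's Hermitization. At bounded degree these entries do not concentrate, and for general $B$ there is no tree recursion that determines them. We therefore do not identify them. We follow only two truncated means, $\alpha$ and $\beta$, of the two diagonal blocks $P$ and $Q$, and combine three facts. Up to logarithmic factors, these are:

1. A random entry in a column acts as an absorbing potential, which gives $Q_{xx}\lesssim1/\alpha$ and $P_{xx}\lesssim1/\beta$.
2. In the bulk, $\alpha\beta\gtrsim1$.
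3. The traces of $P$ and $Q$ agree.

Together they bound all diagonal entries. The distinction between typical and atypical vertices comes from [ADK, AT]. The use of distances between random columns and subspaces is in the spirit of [RV].

## 2 Main results

Let $A$ be an $N\times N$ matrix with independent Bernoulli$(d/N)$ entries, and let $B\in\mathbb C^{N\times N}$ be deterministic. We study
$$M=B+Y,\qquad Y=d^{-1/2}A .$$
Write $\operatorname{tr}=N^{-1}\operatorname{Tr}$. For $w\in\mathbb C$, put $D=B-w$ and let $\zeta(w)\in(0,1]$ solve
$$\operatorname{tr}(DD^*+\zeta)^{-1}=1 .$$
Set $\zeta(w)=0$ if there is no positive solution. The closure of $\{\zeta>0\}$ is the support of the deformed circular law associated with $B$ [Zh]. For $\delta\in(0,1)$, its *bulk* is
$$\mathrm S_\delta=\{w:\zeta(w)\ge\delta\}.$$
For $B=0$ this is the disc $|w|^2\le1-\delta$. In general, $|w|\le\|B\|+1$ on $\mathrm S_\delta$.

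### 2.1 Eigenvector delocalization for $M$

A unit vector $u$ is an *approximate eigenvector at $w$* if $\|(M-w)u\|\le1/N$ or $\|(M-w)^*u\|\le1/N$. This includes all normalized left and right eigenvectors.

**Theorem 2.1 (Arbitrary deformation).** *For $\delta\in(0,1)$ and $\nu>0$ there is a constant $C$ such that the following holds for every $B$ and every $d\ge C\log N$. With probability at least $1-N^{-\nu}$, every approximate eigenvector $u$ at any $w\in\mathrm S_\delta$ satisfies*
$$\|u\|_\infty^2\le\frac{(d+\|B\|)^C}{N}.$$

The *graph of $B$* joins $x\ne y$ if $B_{xy}\neq0$ or $B_{yx}\neq0$. The graph of $A$ is defined in the same way. A set $T\subset[N]$ is *connected* if it induces a connected subgraph of the union of these two graphs. For a constant $C_*$, put
$$\Gamma(w)=1\vee\max\Big\{\|(M_{TT}-w)^{-1}\|:\ T\text{ connected},\ 1\le|T|\le C_*\tfrac{\log N}{d}\Big\}\in[1,\infty].$$

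**Theorem 2.2 (Sparse deformation, bounded degree).** *For $\delta\in(0,1)$ and $\nu>0$ there are constants $C_*$ and $C$ such that the following holds. Suppose that the graph of $B$ has degrees at most $\Delta$, where $\Delta\ge2$, and that*
$$d\ge C(1+\|B\|)\log\Delta .$$
*Put $\ell=d+\Delta^{1+\|B\|}+\log N$. With probability at least $1-N^{-\nu}$, every approximate eigenvector $u$ at any $w\in\mathrm S_\delta$ satisfies*
$$\|u\|_\infty^2\le\frac{(\ell\,\Gamma(w))^C}{N}.$$

Let $\operatorname{Num}(B)=\{v^*Bv:\|v\|=1\}$ be the numerical range of $B$.

**Corollary 2.3 (Delocalization off the numerical range).** *In the setting of Theorem 2.2, with $C$ large enough, the following holds with probability $1-O(N^{-1/2})$. Every approximate eigenvector at any $w\in\mathrm S_\delta$ with*
$$\operatorname{dist}(w,\operatorname{Num}(B))\ge(1+\delta)d^{-1/2}$$
*satisfies $\|u\|_\infty^2\le\ell^C/N$. For Hermitian $B$, this applies whenever $w\in\mathrm S_\delta$ and $|\operatorname{Im}w|\ge(1+\delta)d^{-1/2}$.*

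The next statement shows that this region contains most of the eigenvalues.

**Proposition 2.4.** *For $K\ge1$ and $\gamma>0$ there are $\delta>0$ and $C$ with the following property. Fix $\Delta\ge2$ and $d\ge C\log\Delta$. Let $B=B_N$ be Hermitian, with $\|B\|\le K$ and degrees at most $\Delta$. With probability $1-o(1)$, at least $(1-\gamma)N$ eigenvalues of $M$ lie in $\mathrm S_\delta\cap\{|\operatorname{Im}w|\ge\delta\}$, and all their normalized eigenvectors satisfy $\|u\|_\infty^2\le(\log N)^C/N$.*

**Remark 2.5 (Examples).** Proposition 2.4 applies to the Anderson model on a discrete torus of any fixed dimension, with any bounded potential, even when all eigenvectors of $B$ are localized. Corollary 2.3 also applies to critical graphs that are only partly directed. Take $d\asymp\log N$, and let $\sqrt d\,B$ be the adjacency matrix of an independent undirected Erdős–Rényi graph of expected degree $O(\log N)$. With high probability, $\Delta=O(\log N)$ and $\|B\|=O(\sqrt{\log N})$, so $\ell=N^{o(1)}$.

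**Remark 2.6 (Optimality).** If $d\le(1-c)\log N$, then $A$ has zero columns with high probability. For diagonal $B$, each zero column gives a standard basis vector as an eigenvector. Already for $B=0$ its eigenvalue lies in the bulk. So the order $\log N$ in Theorem 2.1 is necessary, and $\Gamma(w)$ cannot be removed from Theorem 2.2.

**Remark 2.7 (What is not proved).** We do not treat the spectral edge or random edge weights, both of which [AT] covers for $B=0$. The exponents $C$ are not optimized. Dense $B$ at bounded degree remains open.

### 2.2 Resolvent bounds for the Hermitization

Put $X=M-w$. For $\eta>0$,
$$\begin{pmatrix}-\mathrm i\eta&X\\X^*&-\mathrm i\eta\end{pmatrix}^{-1}=\begin{pmatrix}\mathrm iP&R^*\\R&\mathrm iQ\end{pmatrix},\tag{2.1}$$
where
$$P=\eta(XX^*+\eta^2)^{-1},\qquad Q=\eta(X^*X+\eta^2)^{-1},\qquad R=X^*(XX^*+\eta^2)^{-1}.$$
With $s=16/\delta$, define
$$F_a(P)=\eta+\frac1N\sum_y\min\{P_{yy},sa\}.$$
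The ratio $F_a(P)/a$ decreases strictly from $\infty$ to $0$ as $a$ increases. Hence there are unique $\alpha,\beta\ge\eta$ with
$$F_\alpha(P)=\alpha,\qquad F_\beta(Q)=\beta .\tag{2.2}$$

*Case I* refers to the hypotheses of Theorem 2.1, with $\ell=d+\|B\|$ and $\Gamma(w):=1$. *Case II* refers to those of Theorem 2.2.

**Theorem 2.8.** *In either case, there is $C_2=C_2(\delta,\nu)$ such that the following holds. Let $w\in\mathrm S_\delta$, $\Gamma\ge1$ and $\eta$ be deterministic. Put $L=\ell\Gamma$ and assume $L^{C_2}/N\le\eta\le1$. On the event $\{\Gamma(w)\le\Gamma\}$, outside an event of probability $N^{-\nu}$,*
$$\max_x\,(P_{xx}\vee Q_{xx})\le\tfrac12L^{13},\qquad\alpha\beta\ge\zeta(w)-\tfrac\delta2,\qquad\alpha\wedge\beta\ge L^{-5}.\tag{2.3}$$

### 2.3 Notations

We fix $\varepsilon=c_0\delta^2$ with a small absolute constant $c_0$. Constants $c>0$ depend only on $\delta$, and constants $C$ on $\delta$ and $\nu$. We first choose $C_*$, then the constant in the lower bound on $d$, and finally $C_2$. No exponent in a bound $L^C$ depends on $C_2$. With
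$$\kappa=(N\eta)^{-1/8},$$
every quantity $L^C\kappa^{1/2}$ is therefore as small as we wish. We may assume that $N$, and hence $L\ge\ell\ge\log N$, is large.

*Very high probability* means that the failure probability is at most $N^{-\nu'}$, where $\nu'$ can be made arbitrarily large by increasing these constants. Polynomial union bounds are thus harmless. By Chernoff's bound, with very high probability,
$$\text{all rows and columns of }Y\text{, and in Case II of }X\text{, have }\ell^1\text{-norm at most }\ell^2.\tag{2.4}$$

A *line* is a row or a column. If $X^\circ$ arises from $X$ by deleting lines, we define $P^\circ,Q^\circ,R^\circ$ by the formulas above and extend them by zero. We write $G=(P,Q,R)$ and $\|v\|_P^2=v^*Pv$. An *entry of $A$* always means a nonzero entry. Passing to $X^*$ exchanges rows with columns and $P$ with $Q$, and preserves our hypotheses. Every statement below therefore has a mirror image, which we use freely.

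## 3 Preliminaries

The lemmas of this section are proved in Section 7.

### 3.1 Resolvent identities

**Lemma 3.1.** *The following hold for any rectangular $X$ and any vector $v$.*

*(a) We have $XR=1-\eta P$, $X^*P=\eta R$ and $P^2+R^*R=P/\eta$. Also $\|P\|,\|Q\|,2\|R\|\le1/\eta$. As functions of $\eta$, $\eta P$ is nondecreasing and $P/\eta$ is nonincreasing. If $X$ is square, then $\operatorname{tr}P=\operatorname{tr}Q$. With $\mathcal E(f)=\eta\|f\|^2+\eta^{-1}\|Xf\|^2$,*
$$Q_{xx}=\max\{|f_x|^2:\mathcal E(f)\le1\}.$$

*(b) If the column $\rho=Xe_x$ is deleted and $\pi=(Rv)_x$, then*
$$Q_{xx}^{-1}=\eta+\|\rho\|_{P^\circ}^2,\qquad Pv=P^\circ(v-\pi\rho),\qquad\|v\|_P^2=\|v-\pi\rho\|_{P^\circ}^2+\eta|\pi|^2 .$$
*If the columns in a set $T$ are deleted, then $\mathcal E(f)\ge\|\sum_{z\in T}f_zXe_z\|_{P^\circ}^2$.*

*(c) If row $y$ is deleted and $\rho=X^*e_y$, then*
$$P_{yy}^{-1}=\eta+\|\rho\|_{Q^\circ}^2,\qquad P\ge P^\circ,\qquad Rv=R^\circ v+(Pv)_yQ^\circ\rho .$$

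*(d) Let $X=\begin{pmatrix}X_1&Y_1\\Y_2&X^\circ\end{pmatrix}$, where $X_1$ has row set $T$, and put $Z=X_1-Y_1R^\circ Y_2$. Then*
$$(P_{TT})^{-1}=\eta+Y_1Q^\circ Y_1^*+Z(\eta+Y_2^*P^\circ Y_2)^{-1}Z^*.$$

*(e) Deleting one line changes each of $P,Q,R$ by a matrix of rank at most one and norm at most $1/\eta$.*

### 3.2 Averaging

The distance between two triples $G,G'$ is $N^{-1}$ times the sum of the trace norms of the three differences. For a set $\mathcal O$ of triples, $\mathcal O^+$ denotes its $\kappa^2$-neighbourhood. The next lemma is a recursive moment estimate, related to the concentration method of [Ch].

**Lemma 3.2.** *Let $\phi_1,\dots,\phi_N$ be functions of triples with values in $[0,1]$, whose average $\bar\phi$ is $L^C$-Lipschitz. Suppose that for each $x$ one can delete a deterministic set of at most $L^C$ lines so that*
$$\mathbb E[\phi_x(G)\mid X^\circ]\le q\qquad\text{whenever }G^\circ\in\mathcal O^+ .$$
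*Then $\bar\phi(G)\le2q+\kappa$ with very high probability on $\{G\in\mathcal O\}$.*

### 3.3 Typical vertices

Fix deterministic numbers
$$a,b\in[L^{-14},L^{14}],\qquad ab\ge\delta/4 .\tag{3.1}$$
Let $\Omega=\Omega(a,b)$ be the set of triples with $P,Q\ge0$ and
$$\operatorname{tr}P,\ \operatorname{tr}Q\le L^{13},\qquad|F_a(P)-a|\le\varepsilon a,\qquad|F_b(Q)-b|\le\varepsilon b .$$
On $\Omega^+$ the same bounds hold with the right-hand sides doubled.

In the next two lemmas, a deterministic set of lines is deleted. We let $\mathbf c,\mathbf c'$ be distinct deleted columns of $Y$, restricted to the remaining rows. We let $\mathbf r^*$ be a deleted row of $Y$, restricted to the remaining columns. Probabilities are conditional on $X^\circ$.

**Lemma 3.3 (Sampling).** *If $G^\circ\in\Omega^+$, each of the following fails with probability at most $\kappa^2$.*

*(i) The numbers $\mathbf c^*P^\circ\mathbf c'$, $\ \mathbf r^*R^\circ\mathbf c$ and $\mathbf c^*P^\circ\mathbf c-\sum_y\mathbf c_y^2P^\circ_{yy}$ have modulus at most $\kappa$.*

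*(ii) $|\mathbf c^*P^\circ v|\le\kappa\|v\|_{P^\circ}$ for all $v$ in a given subspace of dimension at most two.*

*(iii) $|\mathbf r^*R^\circ v|\le\kappa\|v\|_{P^\circ}$ for a given $v$.*

**Lemma 3.4 (Typical vertices).** *Put $p=e^{-cd}+\kappa$. There is a set $\Omega'\subset\Omega$ such that $G\in\Omega'$ with very high probability on $\{G\in\Omega\}$, and the following hold.*

*(i) On $\Omega'$, at most $3pN$ indices satisfy $P_{yy}>sa$.*

*(ii) If $G^\circ\in(\Omega')^+$, each of the bounds*
$$|\eta+\mathbf c^*P^\circ\mathbf c-a|\le4\varepsilon a,\qquad|\eta+\mathbf r^*Q^\circ\mathbf r-b|\le4\varepsilon b$$
*fails with probability at most $6dp$.*

### 3.4 Sets of columns

At bounded degree, a positive fraction of the vertices is atypical. The next lemma shows that a single well-placed entry of $A$ prevents a set of columns from being nearly dependent.

**Lemma 3.5.** *Let $T\subset[N]$ and $v\in\mathbb C^N$ be deterministic, and let $1\le|T|,\Theta\le L^C$. Delete the columns in $T$, and condition on $A$ outside $T^c\times T$. Suppose that $G^\circ\in\Omega^+$ and $\eta\le a/2$. With conditional probability at least $1-e^{-cd|T|}$,*
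$$\Big\|\sum_{z\in T}f_zXe_z+tv\Big\|_{P^\circ}^2\ge\frac a{48d\Theta^2}$$
*for all $t\in\mathbb C$ and all $f$ with $\Theta^{-1}\le|f_z|\le1$ for every $z\in T$.*

**Lemma 3.6 (Connected sets).** *In Case II the following hold.*

*(i) The expected number of connected sets of size $j$ is at most $N(e(\Delta+2d))^j$.*

*(ii) With probability $1-O(N^{-1/2})$, we have $\Gamma(w)\le\ell^2$ for all $w$ with $\operatorname{dist}(w,\operatorname{Num}(B))\ge(1+\delta)d^{-1/2}$.*

## 4 Resolvent bounds for the Hermitization

In this section we prove Theorem 2.8. The numbers $a,b$ satisfy (3.1).

### 4.1 Upper bounds on the diagonal entries

**Proposition 4.1.** *With very high probability on $\{G\in\Omega,\ \Gamma(w)\le\Gamma\}$,*
$$\max_xQ_{xx}\le L^8/a,\qquad\max_yP_{yy}\le L^8/b .\tag{4.1}$$
*In Case I, for each deterministic $v$ we also have, with very high probability on $\{G\in\Omega\}$,*
$$\max_x|(Rv)_x|^2\le L^8\|v\|_P^2/a .\tag{4.2}$$

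*Proof.* By symmetry it suffices to treat $Q$ in (4.1). If $\eta>a/2$, then both the bound on $Q$ and (4.2) follow from Lemma 3.1(b). So assume $\eta\le a/2$. By Lemma 3.1(e), $G\in\Omega$ implies $G^\circ\in\Omega^+$ after any deletion of at most $L^C$ lines.

*Case I.* Apply Lemma 3.5 with $T=\{x\}$ and $\Theta=1$. Since $d\ge C\log N$, with very high probability
$$\|Xe_x+tv\|_{P^\circ}^2\ge\frac a{48d}\qquad\text{for all }t .$$
The first and third identities of Lemma 3.1(b) now give (4.1) and (4.2).

*Case II.* Put $k=\lfloor C_*\log N/d\rfloor+1$ and $\Theta=2\Gamma\ell^3$. Whether $T$ is connected depends only on $A_{TT}$, which is fixed by the conditioning in Lemma 3.5. By Lemma 3.6(i), the probability that $G\in\Omega$ and the conclusion of Lemma 3.5 fails for some connected $k$-set is at most
$$N\big(e(\Delta+2d)e^{-cd}\big)^k\le Ne^{-cdk/2}\le N^{1-cC_*/2}.$$
We exclude this event and assume (2.4).

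Choose $f$ with $\mathcal E(f)\le1$ and $m^2:=\|f\|_\infty^2=\max_xQ_{xx}$. Let $T$ be the connected component of $\{z:|f_z|\ge m/\Theta\}$ that contains a point where $|f|$ is maximal.

Suppose first that $|T|<k$. Then
$$f_T=X_{TT}^{-1}\big((Xf)_T-X_{TT^c}f_{T^c}\big).\tag{4.3}$$
Every neighbour $z\notin T$ of $T$ has $|f_z|<m/\Theta$, and $\|Xf\|\le\sqrt\eta$. Therefore
$$m\le\Gamma\big(\sqrt\eta+\sqrt k\,\ell^2m/\Theta\big)\le\Gamma\sqrt\eta+m/2 .$$
Since $\eta a\le2\eta(\eta+\operatorname{tr}P)\le4$, we obtain $m^2\le16\Gamma^2/a$.

If $|T|\ge k$, then $T$ contains a connected set $T_0$ of size $k$. Lemma 3.1(b) and Lemma 3.5 for $T_0$ give
$$1\ge\mathcal E(f)\ge\frac{m^2a}{48d\Theta^2}.$$
In both cases $m^2\le L^8/a$. ∎

### 4.2 Lower bound on the product

**Proposition 4.2.** *If $ab<\zeta(w)-\delta/4$, then $G\notin\Omega(a,b)$ with very high probability.*

*Proof.* Put $W=(ab+DD^*)^{-1}$ and $\zeta=\zeta(w)$. By convexity and Jensen's inequality,
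$$\operatorname{tr}W\ge1+(\zeta-ab)\operatorname{tr}(\zeta+DD^*)^{-2}\ge1+\delta/4 .$$
We show that, with very high probability on $\{G\in\Omega\}$,
$$\operatorname{tr}W\le1+O(\varepsilon/\delta),\tag{4.4}$$
with an absolute implied constant. For small $c_0$ the two bounds are incompatible, which proves the proposition. By Lemma 3.4 we may assume $G\in\Omega'$.

**Case I.** Here $p\le2\kappa$. Lemma 3.4(i) and (4.1) give
$$\operatorname{tr}P\le F_a(P)+3pL^8/b\le(1+2\varepsilon)a .\tag{4.5}$$
Define
$$E_y=\big((DR+bP-1)W\big)_{yy},\qquad E'_x=\big((D^*P-aR)WD\big)_{xx}.$$
By cyclicity of the trace, the terms containing $R$ cancel in the following sum:
$$\frac aN\sum_yE_y+\frac1N\sum_xE'_x=\operatorname{tr}P-a\operatorname{tr}W .\tag{4.6}$$
Write $v=We_y$ when treating $E_y$, and $v=WDe_x$ when treating $E'_x$. Lemma 3.1(a) gives
$$E_y=(b-\eta)(Pv)_y-(YRv)_y,\qquad E'_x=(\eta-a)(Rv)_x-(Y^*Pv)_x .\tag{4.7}$$
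We use $|(Pv)_z|^2\le P_{zz}\|v\|_P^2$ together with (2.4), (4.1) and (4.2). They show that, with very high probability, for all $x$ and $y$,
$$|E_y|\le L^C\|v\|_P,\qquad|E'_x|\le L^C\|v\|_P .\tag{4.8}$$
We now improve these bounds for most indices.

*Rows.* Delete row $y$ and suppose $G^\circ\in(\Omega')^+$. Write $X^*e_y=\rho_0+\mathbf r$ with $\rho_0=D^*e_y$, and put $\pi=(Pv)_y$. By (4.7) and Lemma 3.1(c),
$$E_y=(b-\eta-\mathbf r^*Q^\circ\mathbf r)\pi-(\mathbf r^*Q^\circ\rho_0)\pi-\mathbf r^*R^\circ v .$$
By Lemmas 3.3 and 3.4, with conditional probability at least $1-7dp$,
$$|b-\eta-\mathbf r^*Q^\circ\mathbf r|\le4\varepsilon b,\qquad|\mathbf r^*Q^\circ\rho_0|\le\kappa\|\rho_0\|_{Q^\circ},\qquad|\mathbf r^*R^\circ v|\le\kappa\|v\|_P .$$
On this event, $P_{yy}^{-1}\ge\frac12(b+\|\rho_0\|_{Q^\circ}^2)$. Since $|\pi|^2\le P_{yy}\|v\|_P^2$, we get
$$|E_y|\le7\varepsilon\sqrt b\,\|v\|_P\le7\varepsilon(1+b\|v\|_P^2).\tag{4.9}$$

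*Columns.* Delete column $x$ and suppose $G^\circ\in(\Omega')^+$. Write $Xe_x=\rho_0+\mathbf c$ with $\rho_0=De_x$. Put $\pi=(Rv)_x$ and $v'=v-\pi\rho_0$. By (4.7) and Lemma 3.1(b),
$$E'_x=(\eta+\mathbf c^*P^\circ\mathbf c-a)\pi-\mathbf c^*P^\circ v',\qquad\|v\|_P^2=\|v'-\pi\mathbf c\|_{P^\circ}^2+\eta|\pi|^2 .$$
The vector $v'$ lies in the deterministic space spanned by $v$ and $\rho_0$. So with conditional probability at least $1-7dp$,
$$|\mathbf c^*P^\circ v'|\le\kappa\|v'\|_{P^\circ},\qquad|\eta+\mathbf c^*P^\circ\mathbf c-a|\le4\varepsilon a .$$
On this event, $\|v\|_P^2\ge\frac12(\|v'\|_{P^\circ}^2+a|\pi|^2)$, and hence
$$|E'_x|\le7\varepsilon\sqrt a\,\|v\|_P\le7\varepsilon(a+\|v\|_P^2).\tag{4.10}$$

*Averaging.* Put
$$\phi_y=1\wedge\big(|E_y|-7\varepsilon(1+b\|v\|_P^2)\big)_+ .$$
Both $E_y$ and $\|v\|_P^2=(WPW)_{yy}$ are diagonal entries of matrices that are affine in $G$. Since the sum of the moduli of the diagonal entries is at most the trace norm, $\bar\phi$ is $L^C$-Lipschitz. Lemma 3.2 and (4.9) give $\bar\phi\le L^C\kappa$. By (4.8) and Cauchy–Schwarz,
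$$\frac1N\sum_y|E_y|\le7\varepsilon(1+b\operatorname{tr}WPW)+\frac1N\sum_y\phi_y(1+|E_y|)=O(\varepsilon/\delta)+O(L^C\kappa^{1/2}).$$
Here we used (4.5), $\|W\|\le1/(ab)$ and $ab\ge\delta/4$. The same argument with (4.10) and $\|WD\|^2\le1/(4ab)$ gives $N^{-1}\sum_x|E'_x|=O(\varepsilon a/\delta)$. Now (4.4) follows from (4.5) and (4.6).

**Case II.** In this case we must allow for a positive fraction of uncontrolled vertices, so we argue locally.

The spectrum of $S=ab+DD^*$ lies in $[\delta/4,\,4(1+\|B\|)^2]$. A rescaled Chebyshev polynomial $h$ of degree $n\le C(1+\|B\|)$ satisfies $h(0)=1$ and $h^2\le\varepsilon\delta/4$ on this interval. Fix $y$. Let $T\subset T'\subset T''$ be the balls around $y$ of radii $2n$, $2n+1$ and $2n+2$ in the graph of $B$. The vector $g=S^{-1}(1-h(S))e_y$ is a polynomial in $S$ of degree less than $n$ applied to $e_y$, so it is supported in $T$. Therefore
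$$\big((S_{TT})^{-1}\big)_{yy}\ge2\operatorname{Re}g_y-g^*Sg=\big(W(1-h(S)^2)\big)_{yy}\ge W_{yy}-\varepsilon .\tag{4.11}$$
By the definition of $\ell$ and the lower bound on $d$,
$$|T''|\le j:=\Delta^{2n+3}\le\min\{\ell^C,e^{cd/2}\}.$$

Deleting the rows in $T''\setminus T$ can only decrease $P$, by Lemma 3.1(c). The resulting matrix has the block form
$$\begin{pmatrix}X_{TT'}&Y_1\\Y_2&X^\circ\end{pmatrix},$$
where $X^\circ$ lacks the rows $T''$ and the columns $T'$. By the choice of the balls, $Y_1$ and $Y_2$ are submatrices of $Y$.

Suppose $G^\circ\in(\Omega')^+$. By Lemmas 3.3 and 3.4, the following hold except with conditional probability $j^2d/N+3j^2\kappa^2+12jdp\le\varepsilon$:
$$X_{TT'}=D_{TT'},\qquad\|Y_1R^\circ Y_2\|\le j\kappa,$$
$$\eta+Y_1Q^\circ Y_1^*\le(1+5\varepsilon)b,\qquad\eta+Y_2^*P^\circ Y_2\ge(1-5\varepsilon)a .$$
Since $D_{TT'}D_{TT'}^*=(DD^*)_{TT}$, Lemma 3.1(d) then gives $(P_{TT})^{-1}\le(1+7\varepsilon)a^{-1}S_{TT}$. By (4.11),
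$$P_{yy}\ge\lambda_y:=(1-7\varepsilon)a(W_{yy}-\varepsilon).$$

Note that $\lambda_y\le1/b\le sa$. Lemma 3.2, applied to $\phi_y=b(\lambda_y-P_{yy})_+$, gives $\bar\phi\le3\varepsilon$. Consequently
$$(1+\varepsilon)a\ge F_a(P)\ge\frac1N\sum_y\lambda_y-\frac{3\varepsilon}b .$$
Dividing by $a$ proves (4.4). ∎

### 4.3 Bootstrapping

*Proof of Theorem 2.8.* Choose $O(\log N)$ scales decreasing from $1$ to $\eta$, with consecutive ratios at most $\sqrt2$. We work on the event that Propositions 4.1 and 4.2 hold at all these scales, for all powers $a,b$ of $1+\varepsilon$ satisfying (3.1).

At scale $1$ we have $P,Q\le1$ and $\alpha,\beta\ge1$, so (2.3) holds. Suppose that (2.3) holds at one scale, and pass to the next. By Lemma 3.1(a), every diagonal entry changes by a factor of at most $\sqrt2$. The equations (2.2) are monotone and homogeneous, so the same is true of $\alpha$ and $\beta$. At the new scale we therefore have
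$$\operatorname{tr}P\le L^{13},\qquad\alpha\beta\ge\delta/4,\qquad\alpha,\beta\le2L^{13}.$$

Round $\alpha$ and $\beta$ up to powers $a$ and $b$ of $1+\varepsilon$. Then (3.1) holds. Also $\alpha\le F_a(P)\le a$ and $\beta\le F_b(Q)\le b$, so $G\in\Omega(a,b)$. Proposition 4.2 gives $ab\ge\zeta-\delta/4$, and hence $\alpha\beta\ge\zeta-\delta/2\ge\delta/2$.

By Proposition 4.1 and the equality of the traces,
$$\alpha\le1+\operatorname{tr}P=1+\operatorname{tr}Q\le1+L^8/\alpha .$$
Thus $\alpha\le2L^4$, and likewise $\beta\le2L^4$. The bound on the product now gives $\alpha,\beta\ge\delta/(4L^4)$. Inserting this into (4.1) bounds all diagonal entries by $4L^{12}/\delta\le L^{13}/2$. This proves (2.3) at the new scale. ∎

## 5 Eigenvalue locations of $M$

This section proves the eigenvalue count in Proposition 2.4. It is not used for Theorems 2.1 and 2.2 or Corollary 2.3. Private neighbours and rows of large degree are used here as in [SSS]. Comparing regularized determinants before and after a local change of the graph also appears in [HH].

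Let $B$ be as in Proposition 2.4. Fix $0<\delta'<\delta$, and fix $d\ge C\log\Delta$, where in this section $C$ may depend on $K,\delta,\delta'$. Let $w=w_N\in\mathrm S_\delta$ be any sequence with $|\operatorname{Im}w|\ge\delta$. Then $\ell=O(\log N)$ and $DD^*\ge\delta^2$. Put
$$\mathcal L_\eta=\log\det(XX^*+\eta^2),\qquad\tau=e^{-\sqrt N},\qquad\theta=e^{-(\log N)^2}.$$
Lemma 3.6 and Theorem 2.8, applied on dyadic scales, show that with probability $1-o(1)$,
$$\Gamma(w)\le\ell^2,\qquad\operatorname{tr}P\le(\log N)^C\quad\text{for }\eta_*:=\frac{(\log N)^C}N\le\eta\le1 .\tag{5.1}$$
We have $\partial_\eta\mathcal L_\eta=2\operatorname{Tr}P$, and $\eta\operatorname{Tr}P$ is nondecreasing. So (5.1) implies
$$0\le\mathcal F:=\mathcal L_{\eta_*}-\mathcal L_\tau\le\mathcal F_{\max}:=2(\log N)^{2C}\sqrt N .\tag{5.2}$$

**Lemma 5.1.** *There is $\varepsilon_1=\varepsilon_1(d,\Delta)>0$ such that the following holds with probability $1-o(1)$. Every unit vector $f$ with $\|Xf\|\le\theta^2$ or $\|X^*f\|\le\theta^2$ has at least $\varepsilon_1N$ coordinates of modulus at least $\theta$.*

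*Proof.* By symmetry we treat $X$. Let $k$ be as in Proposition 4.1; we may assume $C_*\ge100$. We use two events of probability $1-o(1)$.

First, every connected $T$ with $k\le|T|\le N/2$ has at least $d|T|/4$ entries of $A$ in $T^c\times T$. For given $T$ this fails with probability at most $e^{-d|T|/16}$, independently of $A_{TT}$. So Lemma 3.6(i) proves the claim.

Second, let $\bar S$ be the union of $S$ and its neighbours in the graph of $B$. Call an entry $(y,z)$ with $z\in S$ *private for $S$* if $y\notin\bar S$ and it is the only entry of $A$ in $\{y\}\times S$. We claim that every $S$ with $n:=|S|\le\varepsilon_1N$ has fewer than $6n$ non-private entries in its columns. Otherwise, $\bar S$ together with $3n$ further rows contains $6n$ entries in the columns $S$. For given $n$, this has probability at most
$$\binom Nn\binom N{3n}\binom{(\Delta+4)n^2}{6n}\Big(\frac dN\Big)^{6n}\le\Big(\frac{C_{d,\Delta}\,n}N\Big)^{2n}.$$
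The sum over $n\le\varepsilon_1N$ is $o(1)$ if $\varepsilon_1$ is small.

Now assume also (2.4) and (5.1). Put $\theta_j=N^{-1/2}(4\ell^5)^{-j}$ and $S_j=\{z:|f_z|\ge\theta_j\}$ for $j\le2\log_2N+4$. Then $\theta_j\ge\theta$ and $S_0\ne\emptyset$. Suppose $|S_{j+2}|\le\varepsilon_1N$.

A component $T$ of $S_{j+1}$ that meets $S_j$ has at least $k$ elements. Otherwise (4.3) would give $\theta_j\le\ell^2(\theta^2+\ell^3\theta_{j+1})<\theta_j$. By the first event, the columns $S_{j+1}$ therefore contain at least $d|S_j|/4$ entries. None of them is private for $S_{j+2}$, because a private entry in row $y$ would give
$$|(Xf)_y|\ge d^{-1/2}\theta_{j+1}-\ell^2\theta_{j+2}>\theta^2 .$$
By the second event, $|S_{j+2}|\ge d|S_j|/24\ge2|S_j|$. This doubling cannot occur more than $\log_2N$ times, so some $S_j$ has more than $\varepsilon_1N$ elements. ∎

**Lemma 5.2.** *With probability $1-o(1)$, the smallest singular value of $X$ exceeds $\tau$.*

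*Proof.* Fix a constant $h\ge d$. Choose $y$ uniformly, and replace row $y$ of $A$ by independent Bernoulli$(h/N)$ variables. Primes refer to the resulting matrix. The density of the law of $A'$ with respect to that of $A$ is an average of $N$ independent variables of mean one and variance at most $e^{2h^2/d}$. The total variation distance between the two laws is therefore $O_h(N^{-1/2})$.

At every scale,
$$\mathcal L'_\eta-\mathcal L_\eta=\log(P_{yy}/P'_{yy}).\tag{5.3}$$
This is $O(\log N)$ for $\eta=\eta_*$. At $\eta=\tau$, define
$$\chi=\frac{\log(P_{yy}/\tau)}{2\sqrt N}\in[-o(1),1],$$
and define $\chi'$ in the same way. Then $\mathcal F'-\mathcal F=2\sqrt N(\chi'-\chi)+O(\log N)$.

The expectations of $\mathcal F\wedge\mathcal F_{\max}$ and $\mathcal F'\wedge\mathcal F_{\max}$ differ by $O_h(\mathcal F_{\max}N^{-1/2})=o(\sqrt N)$. By (5.2), the truncation is inactive with probability $1-o(1)$, and $|\mathcal F'-\mathcal F|=O(\sqrt N)$ always. Hence
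$$\mathbb E\chi=\mathbb E\chi'+o(1).$$

If $X$ has a singular value at most $\tau$, with unit left singular vector $g$, then $P\ge gg^*/(2\tau)$. Lemma 5.1 gives
$$\mathbb E\chi\ge\varepsilon_1\,\mathbb P(s_{\min}(X)\le\tau)-o(1).$$

Let $\mathbf n$ be a unit vector annihilated by all rows of $X$ other than $y$, chosen as a function of those rows. By Lemma 3.1(c), $P'_{yy}\le\tau/\|X'\mathbf n\|^2$. Thus $\chi'=o(1)$ unless $|(X'\mathbf n)_y|=\|X'\mathbf n\|\le\theta^2$. In that event, Lemma 5.1 for $X'$ shows that $\mathbf n$ has $\varepsilon_1N$ coordinates of modulus at least $\theta$, up to probability $o(1)$.

We use the Kolmogorov–Rogozin inequality [Ro] in the following form. Let $\xi_z$ be independent Bernoulli$(q)$ variables with $q\le1/2$, and suppose that $n$ of the numbers $\mathbf n_z$ have modulus at least $\theta$. Then $\sum_z\xi_z\mathbf n_z$ lies in a given disc of radius $\theta/4$ with probability $O((nq)^{-1/2})$.

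Applied to the new row, this gives $\mathbb E\chi'\le O((\varepsilon_1h)^{-1/2})+o(1)$. Let $N\to\infty$ and then $h\to\infty$. ∎

Define
$$U_N(w)=\frac1N\log|\det X|,\qquad U(w)=\frac12\max_{\zeta\ge0}\big[\operatorname{tr}\log(DD^*+\zeta)-\zeta\big].$$

**Lemma 5.3.** *With probability $1-o(1)$, $|U_N(w)-U(w)|\le\delta'/\delta$.*

*Proof. Upper bound.* Let $D'=D+\mathbb EY$, and let $\sigma^2\le1/N$ be the variance of an entry of $Y$. Expand $\det X$ in minors of $Y-\mathbb EY$. Distinct minors are orthogonal, and one of size $j$ has second moment $j!\sigma^{2j}$. By the Cauchy–Binet formula,
$$\mathbb E|\det X|^2=\int_0^\infty e^{-t}\det(D'D'^*+\sigma^2t)\,\mathrm dt\le N\int_0^\infty e^{-N\zeta}\det(D'D'^*+\zeta)\,\mathrm d\zeta .$$
Since $D'-D$ has rank one and $DD^*\ge\delta^2$, interlacing allows us to replace $D'$ by $D$ at the cost of a bounded factor. The derivative of $\operatorname{tr}\log(DD^*+\zeta)-\zeta$ is at most $-1/2$ for $\zeta\ge2$. Hence $\mathbb E|\det X|^2=O(Ne^{2NU})$. Markov's inequality gives $U_N\le U+o(1)$ with probability $1-o(1)$.

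*Lower bound.* Put $\eta=N^{-1/3}$. For $t\in[0,1]$, let $X_t=D+d^{-1/2}A_t$, where $A_t$ has independent Bernoulli$(td/N)$ entries. Adding an entry at $(y,z)$ is a rank-two change of the matrix inverted in (2.1). It changes $\mathcal L_\eta$ by
$$\log\Big(|1+d^{-1/2}R_{zy}|^2+\frac{P_{yy}Q_{zz}}d\Big)\ge\log\Big(1+\frac{P_{yy}Q_{zz}}d\Big)-C|R_{zy}|\log N .$$
For the inequality, distinguish $|R_{zy}|\le1/4$ from the opposite case, in which both logarithms are $O(\log N)$. The average of $|R_{zy}|$ over $y,z$ is at most $N^{-1/6}$, since $\|R\|\le1/\eta$. Pairs that already carry an entry form an expected fraction $O(1/N)$. Differentiating in $t$, we obtain
$$\frac{\mathrm d}{\mathrm dt}\frac{\mathbb E\mathcal L_\eta(X_t)}N\ge\frac d{N^2}\,\mathbb E\sum_{y,z}\log\Big(1+\frac{P_{yy}Q_{zz}}d\Big)-o(1).\tag{5.4}$$

The matrix $X_t/\sqrt t$ is again of our form, with $(B,w,d)$ replaced by $(B/\sqrt t,w/\sqrt t,td)$. Let $\zeta_t$ be its value of $\zeta$; it vanishes for $t\le\delta^2$. We claim that the right-hand side of (5.4) is at least $(\zeta_t-\delta')_+/t-o(1)$. This is clear if $\zeta_t\le\delta'$.

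Otherwise apply Lemma 3.6 and Theorem 2.8 to the rescaled matrix, at scale $\eta/\sqrt t$ and with $\delta'$ in place of $\delta$. Mark its resolvent blocks with a tilde. With probability $1-o(1)$, we have $\alpha\beta\ge\zeta_t-\delta'/2$ and $\alpha,\beta\ge(\log N)^{-C}$. Moreover,
$$tP_{yy}Q_{zz}=\tilde P_{yy}\tilde Q_{zz}\ge\frac{\min\{\tilde P_{yy},s\alpha\}\min\{\tilde Q_{zz},s\beta\}}{1\vee\alpha\beta}.$$
The last expression is at most $s^2$. By (2.2), its average is $(1-o(1))(1\wedge\alpha\beta)$. The claim follows from $\log(1+x)\ge x(1-x)$, once $s^2/(\delta^2d)\le\delta'/4$.

The function $t\mapsto\max_{\zeta\ge0}[\operatorname{tr}\log(DD^*+\zeta)-\zeta/t]$ has derivative $\zeta_t/t$. It equals $\operatorname{tr}\log DD^*$ for $t\le\delta^2$, and $2U$ at $t=1$. Integrating (5.4) thus gives
$$N^{-1}\mathbb E\mathcal L_\eta\ge2U-2\delta'\log(1/\delta)-o(1).$$
By (5.3), changing one row changes $\mathcal L_\eta$ by $O(\log N)$. The bounded differences inequality therefore gives the same bound for $N^{-1}\mathcal L_\eta$ with probability $1-o(1)$.

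Finally, $\mathcal L_\eta-\mathcal L_\tau=o(N)$ by (5.1) and (5.2). If $s_{\min}(X)>\tau$, then
$$\mathcal L_\tau-\mathcal L_0\le2\tau\operatorname{Tr}P|_{\eta=\tau}\le2\eta_*\operatorname{Tr}P|_{\eta=\eta_*}=o(N).$$
Since $\mathcal L_0=2NU_N$, Lemma 5.2 completes the proof. ∎

*Proof of Proposition 2.4.* We use the following known facts. The function $U$ is the logarithmic potential of a probability measure $\mu_B$, the Brown measure of $B$ plus a free circular element [Zh, Section 1.2]. This measure has a density bounded by $1/\pi$ [BYZ, Section 7]. For Hermitian $B$, it gives full mass to $\{\zeta>0\}$ [HZ].

We have $DD^*=(B-\operatorname{Re}w)^2+(\operatorname{Im}w)^2$. So $\zeta(w)=(V(\operatorname{Re}w)-(\operatorname{Im}w)^2)_+$ for some function $V$. Each vertical line thus meets $\{0<\zeta<2\delta\}\cup\{|\operatorname{Im}w|<2\delta\}$ in a set of length $O(\sqrt\delta)$. Choose $\delta$, depending on $K$ and $\gamma$, so that this set has $\mu_B$-mass at most $\gamma/2$.

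Let $\psi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\varphi(w)=\psi(\zeta(w)/\delta)\,\psi(|\operatorname{Im}w|/\delta)$. The equation for $\zeta$ has $\zeta$-derivative at most $-1$. By the implicit function theorem, $\|\nabla^2\varphi\|_\infty\le C_{K,\delta}$. If $\mu_M$ is the empirical eigenvalue measure of $M$, then
$$\Big|\int\varphi\,\mathrm d\mu_M-\int\varphi\,\mathrm d\mu_B\Big|\le C_{K,\delta}\int_{\mathrm S_\delta\cap\{|\operatorname{Im}w|\ge\delta\}}|U_N-U|\,\mathrm d^2w .$$
By Lemma 5.3, the area of the part of this region where $|U_N-U|>\delta'/\delta$ tends to zero in probability. Both potentials are bounded in $L^2$ on $\{|w|\le K+1\}$ with probability $1-o(1)$, because $\int|\lambda|^2\,\mathrm d\mu_M\le\operatorname{tr}MM^*=O(1)$. For small $\delta'$, the right-hand side is therefore at most $\gamma/2$ with probability $1-o(1)$. This proves the count. The bound on the eigenvectors is Corollary 2.3. ∎

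## 6 Proofs of main results

*Proof of Theorems 2.1 and 2.2.* We may assume $\ell^3\le N$, since the claims are trivial otherwise. Choose a deterministic $N^{-2}$-net of $\mathrm S_\delta$, contained in $\mathrm S_\delta$, with at most $N^5$ points. Apply Theorem 2.8, with exponent $\nu+6$, to all net points and all powers of two $\Gamma$ for which $\eta=(\ell\Gamma)^{C_2}/N\le1$.

Let $u$ be an approximate eigenvector at $w\in\mathrm S_\delta$. By symmetry, assume $\|(M-w)u\|\le1/N$. We may also assume $(4\ell\Gamma(w))^{C_2}\le N$. A nearest net point $w'$ satisfies $\|(M-w')u\|\le2/N$ and $\Gamma(w')\le2\Gamma(w)$. Choose a power of two $\Gamma\in[2\Gamma(w),4\Gamma(w)]$. By Lemma 3.1(a) at $w'$,
$$|u_x|^2\le Q_{xx}\,\mathcal E(u)\le\frac{L^{13}}2\Big(\eta+\frac4{N^2\eta}\Big)\le\frac{L^{C_2+13}}N$$
for every $x$. ∎

*Proof of Corollary 2.3.* Combine Theorem 2.2, for $\nu=1$, with Lemma 3.6(ii). ∎

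## 7 Proofs of preliminaries

*Proof of Lemma 3.1.* Part (a) follows from the singular value decomposition and $\mathcal E(f)=f^*Q^{-1}f$.

For (b), we have $P^{-1}=(P^\circ)^{-1}+\rho\rho^*/\eta$. The Sherman–Morrison and Schur complement formulas give
$$P=P^\circ-Q_{xx}P^\circ\rho\rho^*P^\circ,\qquad Q_{xx}^{-1}=\eta+\rho^*P^\circ\rho .$$
Then $\pi=\rho^*Pv/\eta=Q_{xx}\rho^*P^\circ v$, and the three identities follow. The last claim of (b) holds because
$$\min_g\big(\eta\|g\|^2+\eta^{-1}\|h+X^\circ g\|^2\big)=\|h\|_{P^\circ}^2 .$$

For (c), block inversion gives
$$P=P^\circ+P_{yy}(e_y-R^{\circ*}\rho)(e_y-R^{\circ*}\rho)^*.$$
Multiplying by $X^*/\eta$ and using $X^*(e_y-R^{\circ*}\rho)=\eta Q^\circ\rho$ gives the formula for $R$.

Part (d) is the Schur complement formula applied to (2.1). Part (e) follows from the formulas above and the norm bounds in (a). ∎

*Proof of Lemma 3.2.* By Lemma 3.1(e), each of the deletions changes $G$ and $\bar\phi(G)$ by at most $h=L^C/(N\eta)$. Let $n=\lceil\nu'\log_2N\rceil$, so that $4nh\le\kappa^2$. Let $\mathcal O_i$ be the closed $2ih$-neighbourhood of $\mathcal O$, and put
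$$m_i=\mathbb E\big[(\bar\phi(G)+2ih)^{n-i}\,\mathbf 1(G\in\mathcal O_i)\big].$$
For $i<n$, write one factor as the average over $x$ of $\phi_x(G)+2ih$. In the $x$-th term, bound the remaining factors by
$$(\bar\phi(G^\circ)+(2i+1)h)^{n-i-1}\,\mathbf 1(G^\circ\in\mathcal O_{i+1/2}).$$
Take the conditional expectation given $X^\circ$, and then pass back from $G^\circ$ to $G$. This gives $m_i\le(q+2ih)m_{i+1}$. Hence $m_0\le(q+2nh)^n$. By Markov's inequality, the event $\{G\in\mathcal O,\ \bar\phi>2q+4nh\}$ has probability at most $2^{-n}$. ∎

*Proof of Lemma 3.3.* By Lemma 3.1(a), the squared Hilbert–Schmidt norms of $P^\circ$ and $R^\circ$ are at most $2NL^{13}/\eta$. Each quantity in (i) is a sum over pairs of distinct entries of $Y$. Its expected modulus is therefore at most
$$\frac d{N^2}\cdot N\Big(\frac{2NL^{13}}\eta\Big)^{1/2}\le L^C\kappa^4 .$$
For a fixed vector $g$, computing mean and variance gives $\mathbb E|\mathbf c^*g|^2\le2d\|g\|^2/N$, and the same holds for $\mathbf r$. Moreover, $\|P^\circ v\|^2+\|R^\circ v\|^2=\|v\|_{P^\circ}^2/\eta$. All claims now follow from Markov's inequality. For (ii), use a basis of the subspace that is orthonormal for $\|\cdot\|_{P^\circ}$, modulo null vectors. ∎

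*Proof of Lemma 3.4.* Let $G^\circ\in\Omega^+$. The sum
$$\eta+\sum_y\mathbf c_y^2\min\{P^\circ_{yy},sa\}\tag{7.1}$$
has mean $F_a(P^\circ)$, and its terms are independent and lie in $[0,sa/d]$. By Bernstein's inequality, it is within $3\varepsilon a$ of $a$, except with probability $e^{-cd}$.

Delete only column $x$, and write $Xe_x=\rho_0+\mathbf c$. By Lemmas 3.1(b) and 3.3, except with probability $p$,
$$Q_{xx}^{-1}\ge(1-3\varepsilon)a-\kappa+\|\rho_0\|_{P^\circ}^2-2\kappa\|\rho_0\|_{P^\circ}\ge a/2 .$$
Apply Lemma 3.2 to $1\wedge(aQ_{xx}-2)_+$ and, by symmetry, to $1\wedge(bP_{yy}-2)_+$. Let $\Omega'$ be the subset of $\Omega$ on which both averages are at most $3p$. Since $sa\ge4/b$, part (i) follows.

If $G^\circ\in(\Omega')^+$, then at most $4pN$ indices satisfy $P^\circ_{yy}>sa$. The support of $\mathbf c$ avoids them except with probability $4dp$. In that case the truncation in (7.1) has no effect, and Lemma 3.3(i) proves the first bound of (ii). The second is its mirror image. ∎

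*Proof of Lemma 3.5.* Put $k=|T|$. Since $\eta\le a/2$, the average of $\min\{P^\circ_{yy},sa\}$ is at least $a/3$. Thus at least $N/(6s)$ rows satisfy $P^\circ_{yy}\ge a/6$. As $\operatorname{tr}P^\circ\le2L^{13}$, the set
$$\mathcal R=\{y\notin T:\ a/6\le P^\circ_{yy}\le48sL^{13}\}$$
has at least $N/(12s)$ elements.

Condition further on $A$ outside $\mathcal R\times T$. For $z\in T$, let $\rho_z$ be the column $Xe_z$ without the contribution of the entries of $A$ in the rows $\mathcal R$. It is now fixed. Let $\Pi$ be the orthogonal projection onto the orthogonal complement of the vectors $(P^\circ)^{1/2}v$ and $(P^\circ)^{1/2}\rho_z$, $z\in T$. Put
$$\xi_y=\Pi(P^\circ)^{1/2}e_y .$$

Call $y\in\mathcal R$ *weak* if $\|\xi_y\|^2<a/12$. Call $y,y'\in\mathcal R$ *linked* if $|\xi_y^*\xi_{y'}|>a/(48dk\Theta)$. Since $\|P^\circ\|\le1/\eta$,
$$\sum_y(P^\circ_{yy}-\|\xi_y\|^2)\le\frac{k+1}\eta,\qquad\sum_{y'}|\xi_y^*\xi_{y'}|^2\le\frac{\|\xi_y\|^2}\eta .$$
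So at most $L^C/\eta$ rows are weak, and each row is linked to at most $L^C/\eta$ rows. We call entries of $A$ weak or linked if their rows are.

The number $n$ of entries in $\mathcal R\times T$ lies in $[dk/(24s),2dk]$, except with probability $e^{-cdk}$. Given $n$, list the entries in random order. They form a uniform sample without replacement from $\mathcal R\times T$. For a fixed $J\subset[n]$, expose the entries outside $J$ first. The probability that every entry in $J$ is weak or linked to an entry outside $J$ is at most $(L^C/(N\eta))^{|J|}$.

Suppose that every entry is weak or linked to another entry. Two-colour a spanning forest of the link graph, and let $J$ be the larger colour class. Then $|J|\ge n/2$, and $J$ has the property just described. This situation therefore has probability at most $2^n(L^C/(N\eta))^{n/2}\le e^{-n}$.

Otherwise, some entry $(y,z)$ is neither weak nor linked to another entry. For $f$ and $t$ as in the statement,
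$$V:=\Pi(P^\circ)^{1/2}\Big(\sum_{z'\in T}f_{z'}Xe_{z'}+tv\Big)=d^{-1/2}\sum_{(y',z')}f_{z'}\xi_{y'},$$
where the last sum runs over the $n$ entries. Hence
$$\sqrt d\,|\xi_y^*V|\ge\frac{\|\xi_y\|^2}\Theta-2dk\cdot\frac a{48dk\Theta}\ge\frac{\|\xi_y\|^2}{2\Theta}.$$
This gives $\|V\|^2\ge\|\xi_y\|^2/(4d\Theta^2)\ge a/(48d\Theta^2)$. Decreasing $c$ absorbs the two failure probabilities. ∎

*Proof of Lemma 3.6.* (i) There are $j^{j-2}$ labelled trees on $j$ vertices. Embed one of them injectively, realizing each edge by an edge of the graph of $B$ or by an entry of $A$ in either orientation. The expected number of such embeddings is at most $N(\Delta+2d)^{j-1}$. Each connected set is counted at least $j!$ times, and $j^{j-2}/j!\le e^j$.

(ii) We may assume $d\le C_*\log N$, since otherwise $\Gamma(w)=1$. For $j\le C_*\log N/d$, the lower bound on $d$ gives $(e(\Delta+2d))^j\le N^{1/4}$. Requiring two more entries of $A$ inside the set, besides those in the spanning tree, costs a factor $(j^2d/N)^2$. So with probability $1-O(N^{-1/2})$, no connected set of such a size has two additional entries.

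On this event, let $T$ be such a set, and call the components of the graph of $B_{TT}$ *blocks*. After the removal of at most one entry, the entries of $A_{TT}$ join the blocks into an oriented tree. Let $X_0$ be $M_{TT}-w$ with that entry of $A$ removed.

The numerical range of each block lies in $\operatorname{Num}(B)$. So the resolvent of each block has norm at most $\sqrt d/(1+\delta)$. Between two blocks there is at most one directed path. Each nonzero matrix element of $X_0^{-1}$ is therefore, up to sign, a single product of $i$ block resolvent elements and $i-1$ factors $d^{-1/2}$, for some $i\ge1$. Its modulus is at most $\sqrt d/(1+\delta)$.

If the removed entry is $(y,z)$, then
$$(M_{TT}-w)^{-1}=X_0^{-1}-\frac{X_0^{-1}e_ye_z^*X_0^{-1}}{\sqrt d+(X_0^{-1})_{zy}} .$$
The denominator has modulus at least $\delta\sqrt d/(1+\delta)$. All matrix elements are thus at most $2\sqrt d/\delta$ in modulus, and the norm is at most $2|T|\sqrt d/\delta\le\ell^2$. ∎
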